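\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\X}{{\rm X}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{{\sf d}}
\newcommand{\R}{\mathbb R}
\newcommand{\haus}{\mathcal H}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\,\mathrm d}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Plateau's laws under lower Ricci bounds]{Isoperimetric clusters and Plateau's laws\\ under lower bounds on the Ricci curvature}
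\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the regularity theory of Almgren and Taylor for soap bubble clusters to $\RCD(K,N)$ spaces. For an arbitrary reference measure, we prove that a volume constrained minimizing cluster almost minimizes the perimeter without constraints, and that its chambers are open sets with density estimates.

On noncollapsed spaces without boundary we prove Plateau's laws. Outside a set of dimension $N-4$, a point where at least three chambers meet is a regular point of the space, the blow-ups there are the triple junction or the tetrahedral cone, and the cluster is locally bi-H\"older equivalent to that cone. The bound is sharp, and in dimension three there are no exceptions. The main step is an Elimination Lemma, which shows that a three-dimensional cone with nonnegative curvature and no boundary carrying a minimizing junction is Euclidean.
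\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A cluster of soap bubbles encloses and separates several prescribed volumes with the least possible area. In Euclidean space its structure is described by two classical theorems. Almgren \cite{Alm} removed the volume constraints and proved regularity almost everywhere. Taylor \cite{Tay} proved \emph{Plateau's laws} in $\R^3$: the interfaces meet in threes at $120^\circ$ along curves, and these curves meet in fours at isolated tetrahedral points. In $\R^N$ the same description holds outside a set of dimension $N-4$, by the work of Simon \cite{Sim} and of Colombo, Edelen and Spolaor \cite{CES}.

The problem makes sense on any metric measure space. For a single bubble in an $\RCD(K,N)$ space, that is, a space with Ricci curvature at least $K$ and dimension at most $N$ in the synthetic sense, there is by now a regularity theory. Antonelli, Pasqualetto and Pozzetta \cite{APP} proved that isoperimetric sets in noncollapsed spaces are open and have Ahlfors regular boundary, and the collapsed case was treated in \cite{APPV}. Mondino and Semola \cite{MS} proved that minimal boundaries in noncollapsed spaces without boundary are H\"older manifolds outside a set of dimension $N-3$; see also \cite{APPS,FMS}. For several bubbles there are existence results in homogeneous metric measure spaces \cite{NPST} and recent L\'evy--Gromov inequalities \cite{LG}, but to our knowledge neither Almgren's theorem nor Taylor's was known in $\RCD$ spaces. The aim of this paper is to prove both.

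We need some terminology. Fix an integer $q\ge2$. A \emph{partition} of an open subset $\Omega$ of $(\X,\sfd,\mm)$ is a $q$-tuple $\cE=(E_1,\dots,E_q)$ of disjoint sets of locally finite perimeter, called \emph{chambers}, which cover $\Omega$ up to a null set. We put
\[
\mu_\cE:=\frac12\sum_iP(E_i,\cdot),\qquad |\cE\triangle\cF|:=\frac12\sum_i\mm(E_i\triangle F_i).
\]

\begin{definition}
A partition $\cE$ is a \emph{$\Lambda$-minimizer} in $\Omega$ if
\begin{equation}\label{eq:min}
\mu_\cE(V)\le\mu_\cF(V)+\Lambda|\cE\triangle\cF|
\end{equation}
whenever $V\Subset\Omega$ is open and $\cF$ agrees with $\cE$ outside a compact subset of $V$. It is a \emph{minimizer} if $\Lambda=0$. It is a \emph{volume constrained minimizer} if, for some constant $L$ in place of $\Lambda$, \eqref{eq:min} holds for those $\cF$ that also satisfy $\mm(F_i\cap V)=\mm(E_i\cap V)$ for all $i$.
\end{definition}

Isoperimetric clusters, with the exterior counted as a chamber, are volume constrained minimizers. So are the constrained minimizers of the perimeter plus a bounded potential energy. Our first result is the analogue of Almgren's theorem.

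\begin{theorem}[Removal of the volume constraints]\label{thm:A}
Let $(\X,\sfd,\mm)$ be an $\RCD(K,N)$ space with $1<N<\infty$, and let $\Omega\subset\X$ be open and connected. Let $\cE$ be a volume constrained minimizer in $\Omega$ whose chambers have positive measure. Then in every open set $U\Subset\Omega$ it is a $\Lambda$-minimizer for some $\Lambda$. In particular the chambers have open representatives, which satisfy the density estimates of Lemma \ref{lem:density} locally in $\Omega$.
\end{theorem}

Almgren restores the volumes with diffeomorphisms, which are not available here. The Deformation Lemma of \cite{APP} controls the cost of adding a ball to one chamber, but the ball may take volume from all the others in unknown proportions. We therefore penalize the constraints, as in \cite{EF}, and show that the penalized minimizers contain balls which exchange volume between two prescribed chambers only.

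From now on chambers are open. The \emph{interface} $\Sigma$ is the set of points of $\Omega$ in the closure of at least two chambers. The \emph{junction set} $J$ is the set of those in the closure of at least three.

For $0\le k\le3$ let $v_0,\dots,v_k\in\R^N$ be the vertices of a regular simplex with unit edges, and let $\cC_k$ be the partition of $\R^N$ into the sets
\[
\{z:\langle v_i,z\rangle>\langle v_j,z\rangle\text{ for all }j\ne i\}.
\]
The interfaces of $\cC_1,\cC_2,\cC_3$ are a hyperplane, the triple junction $Y\times\R^{N-2}$ and the tetrahedral cone $T\times\R^{N-3}$. A \emph{model} is any $\cC_k$, up to an isometry and a choice of labels. We call $x\in\Sigma$ a \emph{Plateau point} if some blow-up of $(\X,\cE)$ at $x$ is a model in $\R^N$, and we write $\cS$ for the set of the other points of $\Sigma$. A \emph{$C^\alpha$ chart} at $x$ is a homeomorphism from a neighborhood of $x$ onto an open subset of $\R^N$, $\alpha$-H\"older together with its inverse, that carries $\cE$ onto a model.

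\begin{theorem}[Plateau's laws]\label{thm:B}
Let $(\X,\sfd,\haus^N)$ be an $\RCD(K,N)$ space without boundary, $N\ge3$. Let $\cE$ be a $\Lambda$-minimizer in an open set $\Omega$, or a partition as in Theorem \ref{thm:A}.
\begin{itemize}
\item[(i)] If $x$ is a Plateau point lying in the closure of exactly $k+1$ chambers, then every blow-up at $x$ is $(\R^N,\cC_k)$, and for every $\alpha\in(0,1)$ there is a $C^\alpha$ chart at $x$.
\item[(ii)] $\dim_H\cS\le N-3$, and if $N\ge4$ then $\dim_H(\cS\cap J)\le N-4$.
\item[(iii)] If $N=3$, every junction point is a Plateau point. The set $\cS$ is countable, and at its points every blow-up is the partition of $\R\times C(\mathbb S^1_\beta)$ by the sign of the first coordinate, where $\mathbb S^1_\beta$ is a circle of length $\beta<2\pi$. For each $\alpha\in(0,1)$, the points of $\Sigma$ without a $C^\alpha$ chart form a locally finite set.
\end{itemize}
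\end{theorem}

Both bounds in (ii) are attained. Indeed, by slicing, the product of a model with any $\RCD$ space is a minimizer, and it suffices to take $\cC_1$ in $\R$, or $\cC_2$ in $\R^2$, times $C(\mathbb S^1_\beta)$ times a Euclidean factor. For two chambers and $\Lambda=0$ the bound $N-3$ is due to \cite{MS}.

The singular set of $\X$ can be dense and of dimension $N-2$. Theorem \ref{thm:B} says that junctions nevertheless obey the Euclidean laws, up to a set of the same dimension as in the Euclidean theory. In dimension three they avoid the singular points of $\X$ altogether. The reason is the following rigidity theorem.

\begin{theorem}[Minimizers in three-dimensional cones]\label{thm:C}
Let $S$ be a closed Alexandrov surface with curvature at least $1$, and let $\cE$ be a conical minimizer in the metric cone $C(S)$ with $n\ge2$ nonempty chambers. If $n=2$, then $S$ is the spherical suspension of a circle and $\Sigma$ is the cone over its equator. If $n\ge3$, then $C(S)=\R^3$ and $\cE$ is $\cC_2$ or $\cC_3$.
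\end{theorem}

Let us describe the proof. Taylor's classification starts from the finite list of geodesic nets on the round sphere with angles of $120^\circ$, and excludes the unwanted ones one at a time. Here the surface is arbitrary and there is no such list. We delete a chamber instead, and give each of its points to the nearest remaining chamber. The Elimination Lemma, Proposition \ref{prop:elim}, states that the resulting partition is again a minimizer. One then reduces the number of chambers to two, where the cone splits off a line, and comparing different reductions shows that the cone is flat. In $\R^3$, the medial axis of a spherical polygon with angles of $120^\circ$ is used by De Lellis and Glaudo in their convex face lemma \cite[Proposition 1.6]{DG}. The case $n=2$ is a conical version of the splitting theorems for area minimizing surfaces, see \cite{AR}.

To pass from cones to general spaces we follow the scheme of \cite{MS,FMS}, which makes up for the lack of a monotonicity formula by taking iterated blow-ups. Two more ingredients are needed for partitions: recovery sequences on varying spaces, and a metric version of the Reifenberg theorem of David, De Pauw and Toro \cite{DDT}, see also \cite{LZ}. The Euclidean results of \cite{Tay,Sim,CES} are used and not reproved.

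Theorem \ref{thm:C} also has consequences for smooth manifolds and convex bodies.

\begin{corollary}\label{cor:D}
Let $(\X,\sfd,\haus^3)$ be an $\RCD(K,3)$ space.
\begin{itemize}
\item[(i)] Suppose that $K=0$ and that $\X$ has Euclidean volume growth and no boundary. If there is a minimizer in $\X$ with at least three nonempty chambers, then $\X=\R^3$.
\item[(ii)] Let $\X$ possibly have boundary. At a junction point of a $\Lambda$-minimizer, every tangent cone of $\X$ is $\R^3$ or a half-space. In particular, the junctions of a relative isoperimetric cluster in a convex body of $\R^3$ reach the boundary only at points with a unique supporting plane.
\end{itemize}
\end{corollary}

\begin{remark}
We do not know whether the charts can be taken bi-Lipschitz, nor what replaces Theorem \ref{thm:B} in collapsed spaces. Also, Theorem \ref{thm:A} allows only Lipschitz perturbations of the perimeter, whereas \cite{APP} allows certain H\"older ones for a single set.
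\end{remark}

\noindent\textbf{Organization of the paper.} Section \ref{sec:2} contains the density estimates and the proof of Theorem \ref{thm:A}. Section \ref{sec:3} treats compactness and monotonicity. In Section \ref{sec:4} we prove the Elimination Lemma and Theorem \ref{thm:C}. In Section \ref{sec:5} we prove Theorem \ref{thm:B} and Corollary \ref{cor:D}.

\section{Volume constrained minimizers}\label{sec:2}

In this section $(\X,\sfd,\mm)$ is any $\RCD(K,N)$ space with $1<N<\infty$. The positive constants $c,C$ depend only on $K,N,q$, unless otherwise indicated.

\subsection{Preliminaries}

Let $\haus^h$ be the codimension one Hausdorff measure, and let $\partial^eE$, $E^{(1)}$, $E^{(0)}$ be the essential boundary, interior and exterior of $E$. By \cite{Amb,ABS,BPS1,BPS2}, a set of locally finite perimeter has density $0$, $1/2$ or $1$ at $\haus^h$-almost every point, and $P(E,\cdot)=\vartheta\haus^h|_{\partial^eE}$ for a constant $\vartheta$ independent of $E$. Hence for a partition the measures $\mu_{ij}:=\vartheta\haus^h|_{\partial^eE_i\cap\partial^eE_j}$ are mutually singular for different pairs $\{i,j\}$, and
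\[
P(E_i,\cdot)=\sum_{j\ne i}\mu_{ij},\qquad\mu_\cE=\sum_{i<j}\mu_{ij}.
\]
Inspecting densities gives two rules. If $\cG$ equals $\cF$ in a set $A$ of locally finite perimeter and equals $\cE$ outside it, and $\mu_\cE(\partial^eA)=\mu_\cF(\partial^eA)=0$, then
\begin{equation}\label{eq:glue}
\mu_\cG=\mu_\cF|_{A^{(1)}}+\mu_\cE|_{A^{(0)}}+P(A,\cdot)|_{\{\cE\ne\cF\}},\qquad\{\cE\ne\cF\}:=\bigcup_{i\ne j}E_i^{(1)}\cap F_j^{(1)}.
\end{equation}
If $\cG$ is obtained by \emph{giving $A$ to the chamber $i$}, that is, $G_i=E_i\cup A$ and $G_j=E_j\setminus A$ for $j\ne i$, then the interfaces between the other chambers can only shrink, so
\begin{equation}\label{eq:give}
\mu_\cG-\mu_\cE\le P(E_i\cup A,\cdot)-P(E_i,\cdot).
\end{equation}
For a ball $B$ of radius $r\le1$ we shall use the relative isoperimetric inequality
\begin{equation}\label{eq:isop}
\min\{\mm(E\cap B),\mm(B\setminus E)\}^{1-\frac1N}\,\mm(B)^{\frac1N}\le CrP(E,B)
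\end{equation}
and the Deformation Lemma \cite[Theorem 1.1]{APP}, which holds for every reference measure:
\begin{equation}\label{eq:def}
P(E\cup B)\le P(E)+\frac{C_0}{r}\,\mm(B\setminus E),\qquad C_0=C_0(K,N)\ge1.
\end{equation}

\subsection{Density estimates}

The next lemma is proved by the classical infiltration argument, see \cite{Leo} and \cite[Chapter 30]{Mag}. We write $B_r(A)$ for the $r$-neighborhood of a set $A$.

\begin{lemma}\label{lem:density}
The chambers of a $\Lambda$-minimizer in $\Omega$ have open representatives such that $\partial E_i=\partial^eE_i$ in $\Omega$, $\Omega=\Sigma\sqcup\bigcup_iE_i$ and $\haus^h(J)=0$. If $r\le\min\{1,1/\Lambda\}$, $x\in\partial E_i$ and $B_{2r}(x)\subset\Omega$, then
\begin{equation}\label{eq:density}
c\le\frac{\mm(E_i\cap B_r(x))}{\mm(B_r(x))}\le1-c,\qquad
c\le\frac{rP(E_i,B_r(x))}{\mm(B_r(x))}\le\frac{r\mu_\cE(B_r(x))}{\mm(B_r(x))}\le C.
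\end{equation}
If $A$ is a set of such points $x$, $M\ge1$ and $Mr\le1$, then
\begin{equation}\label{eq:mink}
\mm(B_{Mr}(A))\le C(M)\,r\,P(E_i,B_r(A)).
\end{equation}
When $K=\Lambda=0$ there is no upper restriction on $r$.
\end{lemma}

\begin{proof}
Let $x$ belong to the support of $\mm|_{E_i}$, and put $B_s=B_s(x)$ and $v(s)=\mm(E_i\cap B_s)>0$. Giving $E_i\cap B_s$ to the chamber $j$, we obtain from \eqref{eq:glue} and the coarea formula that $\mu_{ij}(B_s)\le v'(s)+\Lambda v(s)$ for almost every $s<r$. Summing over $j$ gives $P(E_i\cap B_s)\le qv'+q\Lambda v$. Suppose that $v(r)\le c\,\mm(B_r)$. Then \eqref{eq:isop} gives
\[
\mm(B_r)^{1/N}v^{1-1/N}\le Crv'+Cv .
\]
For small $c$ the last term can be absorbed, and integration yields $v(r)\ge\mm(B_r)/C$. This is a contradiction if $c$ is small enough. Thus $v(r)\ge c\,\mm(B_r)$.

Represent $E_i$ by the open set of points that have a neighborhood almost entirely contained in $E_i$. Every remaining point of $\Omega$ lies in the support of at least two chambers, and hence in the essential boundary of each of them. This proves the first assertions and the volume estimates. Moreover $\haus^h(J)=0$, because three chambers cannot all have density $1/2$ at one point.

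The lower perimeter bound follows from \eqref{eq:isop}. For the upper one, give $B_s$ to one chamber, for some $s\in(r,2r)$ with $P(B_s)\le\mm(B_{2r})/r$. Finally, \eqref{eq:mink} follows from the lower perimeter bound and the doubling property, applied to a maximal disjoint family of balls of radius $r$ centered in $A$.
\end{proof}

\subsection{Removal of the constraints}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Enlarging $U$, we may assume that it is connected and meets every chamber in positive measure. Fix an open set $V$ with $U\Subset V\Subset\Omega$. For integers $k\ge L+1$, let $\cF^k$ minimize
\[
\mu_\cF(V)+(L+1)|\cF\triangle\cE|+k\sum_i|\mm(F_i\cap V)-\mm(E_i\cap V)|
\]
among the partitions that agree with $\cE$ outside $U$. It exists by the direct method, and it is a $3k$-minimizer in $U$. A partition with the correct volumes, on which the functional is at most $\mu_\cE(V)$, equals $\cE$ by the constrained minimality of $\cE$. So it suffices to show that some $\cF^k$ has the correct volumes. Suppose that none has.

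The same observation applies to the limit points of $(\cF^k)$. Hence $\cF^k\to\cE$ in $L^1(V)$ and $\mu_{\cF^k}(V)\to\mu_\cE(V)$. By lower semicontinuity, $P(F^k_l,\cdot)\rightharpoonup P(E_l,\cdot)$ in $V$ for each $l$.

Write $i\sim j$ if $\mu_{ij}(U)>0$ for the partition $\cE$. This graph is connected, since otherwise a nontrivial union of chambers would have zero perimeter in the connected set $U$. For each edge choose a point $z_{ij}\in U$ at which $E_i$ and $E_j$ have density $1/2$ and
\begin{equation}\label{eq:z}
\sum_{l\ne i,j}P(E_l,\overline B_{2R}(z_{ij}))=o\big(\mm(B_R(z_{ij}))/R\big)\qquad\text{as }R\to0.
\end{equation}
By the density theorem for $\haus^h$, this holds at $\mu_{ij}$-almost every point. Put $M=qC_0$ and $\rho=M/k$.

\emph{Claim. If $R$ is small and then $k$ is large, for each ordered pair $i\sim j$ there is $y\in B_R(z_{ij})$ such that $B_\rho(y)\subset F_i^k$, and $B_{2\rho}(y)$ meets $F^k_j$ but no $F_l^k$ with $l\ne i,j$.}

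Suppose that this fails for infinitely many $k$, and write $B_R=B_R(z_{ij})$. Consider
\[
h_k=\min\{1,(\sfd(\cdot,\X\setminus F_i^k)/\rho-1)_+\}.
\]
By \eqref{eq:mink} with $r=1/(3k)$, we have $h_k\to\chi_{E_i}$ in $L^1(B_R)$. The gradient of $h_k$ has norm at most $1/\rho$, and it vanishes almost everywhere outside $\{\rho<\sfd(\cdot,\X\setminus F_i^k)<2\rho\}$. A point $y\in B_R$ of this set has the required properties unless $B_{2\rho}(y)$ meets $\partial F_l^k$ for some $l\ne i,j$. Using \eqref{eq:mink} again, we get along those $k$
\[
P(E_i,B_R)\le\liminf_k\int_{B_R}|\nabla h_k|\de\mm\le C\sum_{l\ne i,j}P(E_l,\overline B_{2R}).
\]
The left side is at least $c\,\mm(B_R)/R$ by \eqref{eq:isop}. For small $R$ this contradicts \eqref{eq:z}, and the claim is proved.

Take $R$ so small that the balls $B_{2R}(z_{ij})$ are disjoint and compactly contained in $U$. The partition $\cF^k$ has a chamber with too much volume and one with too little. Join them by a simple path in the graph. For each step of the path, from $j$ to $i$ say, take $y$ from the claim and give to the chamber $i$ a ball $B_s(y)$, $\rho\le s\le2\rho$, with $\mm(B_s(y)\cap F^k_j)=\eps$. This is possible for all small $\eps>0$, since spheres are negligible. It moves the volume $\eps$ from $j$ to $i$ and affects no other chamber.

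After all the steps, the last term of the functional has decreased by $2k\eps$. By \eqref{eq:give} and \eqref{eq:def}, the other two have increased by at most
\[
q(C_0/\rho+L+1)\eps=(k+q(L+1))\eps .
\]
For large $k$ this contradicts the minimality of $\cF^k$.
\end{proof}

\section{Limits of minimizers}\label{sec:3}

From now on the reference measure is $\haus^N$. We recall from \cite{DPG} that volume is continuous under noncollapsed pointed Gromov--Hausdorff convergence and that tangent cones are metric cones. So are the asymptotic cones, when $K=0$ and the volume growth is Euclidean. A space is \emph{without boundary} if none of its tangent cones is a half-space. This property passes to noncollapsed limits \cite{BNS}.

\subsection{Compactness}

Let $(\X_n,x_n)\to(\X,x)$ be a noncollapsed convergent sequence of $\RCD(K,N)$ spaces, realized in a common proper metric space. We use three facts from \cite[Section 3]{ABS}. Sequences of sets with locally bounded perimeters are precompact in $L^1_{\rm loc}$. The perimeter is lower semicontinuous. Along a subsequence, every bounded set of finite perimeter in $\X$ is an $L^1$ limit of sets in $\X_n$ whose perimeters converge to its own. We first extend the last fact to partitions.

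\begin{lemma}\label{lem:recovery}
Let $r<r'$ and let $\cF$ be a partition of $B_{r'}(x)$ with $\mu_\cF(B_{r'}(x))<\infty$. Along a subsequence, there are partitions $\cF^n$ of $B_r(x_n)$ that converge in $L^1$ to $\cF|_{B_r(x)}$ and satisfy $\limsup_n\mu_{\cF^n}(B_r(x_n))\le\mu_\cF(B_{r'}(x))$.
\end{lemma}

\begin{proof}
The minimizers of $\cG\mapsto\mu_\cG(B_{r'}(x))+\lambda|\cG\triangle\cF|$ converge to $\cF$ as $\lambda\to\infty$, and their perimeter does not exceed that of $\cF$. By a diagonal argument we may thus assume that $\cF$ is a $\lambda$-minimizer in $B_{r'}(x)$.

Then $J\cap\overline B_r(x)$ is compact and $\haus^{N-1}$-null. Given $\eta>0$, cover it by a finite union $W$ of open balls whose radii satisfy $\sum r_a^{N-1}<\eta$. Let $W_n\subset\X_n$ be a union of balls with the same radii and converging centers. Its volume and its perimeter are at most $C\eta$.

The compact sets $K_{ij}=\overline F_i\cap\overline F_j\cap\overline B_r(x)\setminus W$, $i<j$, are pairwise disjoint. Fix $t\in(r,r')$ and $\delta>0$ such that their closed $2\delta$-neighborhoods are disjoint, lie in $B_t(x)$, and meet the closure of no third chamber.

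Label each point of $\X_n$ by a nearest one of the sets $\overline F_i\cap\overline B_t(x)$. This labeling converges to $\cF$ in $L^1$ on $B_t(x)$. For large $n$ it is constant near each point of $\overline B_r(x_n)\setminus(W_n\cup\bigcup B_\delta(K_{ij}))$, because limits of such points are interior to a chamber.

Let $G_i^n$ approximate $F_i\cap B_t(x)$ with converging perimeters, so that the perimeter measures converge weakly. In $B_s(K_{ij})$ replace the labeling by $i$ on $G_i^n$ and by $j$ on its complement. The two labelings have the same $L^1$ limit on $B_{2\delta}(K_{ij})$. By the coarea formula we can therefore choose $s=s_n\in(\delta,2\delta)$ for which the last term in \eqref{eq:glue} tends to zero. Finally give $W_n$ to the first chamber. The resulting partitions have $L^1$ error at most $C\eta+o(1)$, and
\[
\limsup_n\mu_{\cF^n}(B_r(x_n))\le\sum_{i<j}P(F_i,\overline{B_{2\delta}(K_{ij})})+C\eta\le\mu_\cF(B_{r'}(x))+C\eta.
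\]
We conclude by a diagonal argument as $\eta\to0$.
\end{proof}

\begin{proposition}\label{prop:compact}
Let $\cE^n$ be a $\Lambda_n$-minimizer in $B_{R_n}(x_n)$, with $\Lambda_n\to0$ and $R_n\to\infty$. A subsequence converges in $L^1_{\rm loc}$ to a minimizer $\cE$ in $\X$. Moreover $\mu_{\cE^n}\rightharpoonup\mu_\cE$, and $\overline{E_i^n}\to\overline{E_i}$ in the Kuratowski sense for each $i$.
\end{proposition}

\begin{proof}
A limit partition exists by \eqref{eq:density}. Let $\cF$ agree with it outside a compact subset of $B_r(x)$, where $\mu_\cE(\partial B_r(x))=0$, and let $r<r'<r''$. Take $\cF^n$ from Lemma \ref{lem:recovery} for the radii $r',r''$. By the coarea formula, $\cF^n$ can be glued to $\cE^n$ along a sphere of radius in $(r,r')$ at a cost that tends to zero. Minimality gives $\limsup_n\mu_{\cE^n}(B_r(x_n))\le\mu_\cF(B_{r''}(x))$. Letting $r''\downarrow r$, lower semicontinuity shows that $\cE$ is a minimizer. The choice $\cF=\cE$ gives the convergence of the measures. The last assertion follows from the volume estimates in \eqref{eq:density}.
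\end{proof}

\subsection{Monotonicity in cones}

Let $\X=C(S)$ be an $\RCD(0,N)$ cone with vertex $o$, $N\ge2$. For sets, the next statement is in \cite{FMS}.

\begin{lemma}\label{lem:mono}
If $\cE$ is a minimizer in $C(S)$, then $r^{1-N}\mu_\cE(B_r(o))$ is nondecreasing. If it is constant, then $\cE$ is conical.
\end{lemma}

\begin{proof}
Let $M(r)=\mu_\cE(B_r(o))$, let $E_{i,r}\subset S$ be the slice of $E_i$ at radius $r$, and put $a(r)=\frac12r^{N-2}\sum_iP_S(E_{i,r})$. On a cone $|\nabla f|^2=|\partial_rf|^2+r^{-2}|\nabla_Sf|^2$, see \cite{Ket}. Applying this to Lipschitz approximations of the chambers, we get for almost all $s<t$ and all $\theta\in[0,\pi/2]$
\begin{equation}\label{eq:pyth}
\cos\theta\int_s^ta(r)\de r+\frac{s^{N-1}\sin\theta}{2}\sum_i\haus^{N-1}(E_{i,s}\triangle E_{i,t})\le M(t)-M(s).
\end{equation}
At a Lebesgue point $r$ of the slices, compare $\cE$ with the cone over its slice at $r$, gluing along spheres whose radii tend to $r$. This gives $(N-1)M(r)\le ra(r)$. With $\theta=0$ we obtain $rM'\ge(N-1)M$, which is the monotonicity. If the ratio is constant, then $\int_s^ta\ge M(t)-M(s)$, and letting $\theta\downarrow0$ in \eqref{eq:pyth} shows that the slices coincide.
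\end{proof}

Thus blow-ups and blow-downs at the vertex are conical. Call a minimizer in a cone \emph{centered} if the vertex lies in the closure of every nonempty chamber. By Proposition \ref{prop:compact}, a blow-up of a $\Lambda$-minimizer at $x$ is centered, and its nonempty chambers are those whose closure contains $x$.

The Kuratowski convergence also shows that a blow-up of a conical minimizer at a point other than the vertex is a product $\R\times\cE'$ in some $\R\times\X'$. For any minimizing product, $\cE'$ is a minimizer in $\X'$: use a competitor for $\cE'$ over $[-T,T]$ and let $T\to\infty$.

\begin{lemma}\label{lem:2d}
A centered minimizer in $C(\mathbb S^1_\beta)$, $\beta\le2\pi$, with at least two nonempty chambers is $\cC_1$ or $\cC_2$ in $\R^2$.
\end{lemma}

\begin{proof}
A conical minimizer consists of finitely many sectors. If there are two, each has angle at least $\pi$, as one sees by comparing two radii with a chord. If there are at least three, each has angle at least $2\pi/3$, since otherwise two radii could be replaced by a shorter Steiner tree. This settles the conical case. In general, a blow-up and a blow-down at the vertex have the same number of chambers, hence the same density. Lemma \ref{lem:mono} then shows that the minimizer is conical.
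\end{proof}

\section{Elimination Lemma}\label{sec:4}

In this section $S$ and $\cE$ are as in Theorem \ref{thm:C}, and $\X=C(S)$. The nonempty chambers $E_1,\dots,E_n$ are the cones, without the vertex, over open sets $D_1,\dots,D_n\subset S$. We single out $E=E_1$ and $D=D_1$, and put
\[
\rho=\sfd_S(\cdot,S\setminus D),\qquad\rho_j=\sfd_S(\cdot,D_j)\quad(2\le j\le n),\qquad\text{so that }\rho=\min_j\rho_j .
\]
By Lemma \ref{lem:2d}, at a point of $S$ lying in three of the sets $\overline D_i$, every blow-up of $(S,(D_i))$ is $(\R^2,\cC_2)$.

We use freely the first variation formula, the lower semicontinuity of angles and the other basic facts about Alexandrov spaces \cite{BGP,Pet}. Recall that if a locally Lipschitz function on an open subset of $S$ satisfies $f''+f\le0$ along unit speed geodesics, then $\Delta f\le-2f$ as measures \cite{Pet2}.

\subsection{Convexity of the chambers}

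\begin{lemma}\label{lem:barrier}
Let $\Gamma\subset D$ be compact, $\varphi=\sfd_S(\cdot,\Gamma)$ and $s=\min_{S\setminus D}\varphi$. There is no $c>0$ such that $\Delta\varphi\le-c$ in a neighborhood of $\{\varphi=s\}\setminus D$.
\end{lemma}

\begin{proof}
Suppose that $O\subset S\setminus\Gamma$ is such a neighborhood. On the annulus $\{1/2<r<3/2\}$ of $\X$ put $G=\varphi+\eta(r-1)^2$. On $O'=(1/2,3/2)\times O$, the norm of $\nabla G$ is $g(r)=(r^{-2}+4\eta^2(r-1)^2)^{1/2}$. If $\eta>0$ is small, the unit field $Z=\nabla G/g$ satisfies
\[
\operatorname{div}Z=\frac{\Delta\varphi}{r^2g}+\frac1{r^2}\Big(\frac{2\eta r^2(r-1)}{g}\Big)'\le-c'<0\qquad\text{on }O'.
\]
Let $F=\X\setminus E$ and $h=(s+\eps-G)_+$. For small $\eps>0$ the set $F\cap\operatorname{spt}h$ is compact in $O'$. Moreover $\int_Fh>0$, because $F$ is the closure of its interior.

Take Lipschitz functions $f_m\ge0$ that converge to $\chi_F$ in $L^1_{\rm loc}$, with $|\nabla f_m|\haus^3\rightharpoonup P(E,\cdot)$. After multiplying them by a fixed cut-off equal to $1$ near $F$, we may assume that $hf_m$ has compact support in $O'$. Testing the divergence bound with $hf_m$ and letting $m\to\infty$, we obtain
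\[
\int_F|\nabla h|\le\int h\de P(E,\cdot)-c'\int_Fh .
\]
On the other hand, minimality and \eqref{eq:give} give $P(E,\{h>\lambda\})\le P(\{h>\lambda\},E^{(0)})$ for almost every $\lambda>0$. Integrating in $\lambda$ yields $\int h\de P(E,\cdot)\le\int_F|\nabla h|$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:concave}
We have $\rho\le\pi/2$, and $f=\sin\rho$ satisfies $f''+f\le0$ along geodesics in $D$.
\end{lemma}

\begin{proof}
If $\rho(p)>\pi/2$, the Laplacian comparison $\Delta\varphi\le\cot\varphi$ for $\Gamma=\{p\}$ contradicts Lemma \ref{lem:barrier}.

Let $0<s<\pi/2$. We claim that a shortest path $\sigma$ of length less than $s$, with endpoints in $\{\rho\ge s\}$, stays in this set. Otherwise $0<s_0:=\min_\sigma\rho<s$. Shorten $\sigma$ slightly, so that it is the only shortest path between its endpoints and still $\rho>s_0$ at both of them. Let $\varphi=\sfd_S(\cdot,\sigma)$, and let $O$ be the open set where $0<\varphi<\pi/2$ and $\varphi$ is smaller than the distance from the endpoints. It contains $\{\varphi=s_0\}\setminus D$.

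On $O$ the function $\sin\varphi$ satisfies $(\sin\varphi)''+\sin\varphi\le0$. For a smooth surface this is the Hessian comparison for the distance from a geodesic. The general case follows by approximating $S$ with smooth surfaces of curvature at least $1$, see \cite{IRV}; by its uniqueness, $\sigma$ is a limit of shortest paths. Hence $\Delta\varphi\le-\tan\varphi$ on $O$. This contradicts Lemma \ref{lem:barrier} and proves the claim.

Consequently each component of $\{\rho\ge s\}$ that meets $\{\rho>s\}$ is, with its length metric, a compact two-dimensional Alexandrov space of curvature at least $1$. Its boundary is its topological boundary in $S$, since each point of the latter is touched by an exterior ball. The distance from this boundary is $\rho-s$. By Perelman's theorem \cite[Theorem 3.3.1]{Pet}, the sine of the distance from the boundary satisfies the stated differential inequality. Now let $s\to0$.
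\end{proof}

It follows that $u:=\sfd(\cdot,\X\setminus E)$ equals $r\sin\rho$, and that
\begin{equation}\label{eq:nu}
\nu:=-\Delta u=-r^{-1}(\Delta_Sf+2f)
\end{equation}
is a nonnegative Radon measure in $E$.

\subsection{The angle estimate}

Let $W\subset D$ be the relatively closed set where at least two of the functions $\rho_j$ equal $\rho$. For $p\in W$, consider all pairs of shortest paths of length $\rho(p)$ from $p$ to $\overline D_j$ and $\overline D_k$, with $2\le j<k$. Let $\alpha(p)$ be the smallest angle formed at $p$ by such a pair.

\begin{lemma}\label{lem:angle}
For every $p\in W$ we have $\omega(p):=\cos\rho(p)\,\sin(\alpha(p)/2)\ge1/2$.
\end{lemma}

\begin{proof}
The function $\omega$ is lower semicontinuous on $W$. Also $\alpha>0$. Otherwise the two paths would coincide, and an open ball contained in $D$ would touch a junction point, whereas $D$ blows up there to a sector of angle $2\pi/3$.

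Suppose that $p_m\in W$, $\rho(p_m)\to0$ and $p_m\to v$. Then $v$ is a junction point. After rescaling by $\sfd_S(p_m,v)$, the points $p_m$ subconverge to a point on the bisector of a sector of $\cC_2$, and the endpoints of the two paths converge to its projections onto the sides. The comparison angles at $p_m$ tend to $\pi/3$. Hence $\liminf_m\omega(p_m)\ge1/2$.

So if the lemma fails, $\omega$ attains its minimum on a compact subset of $W$. Let $p$ be a minimum point with least $\rho$. Let $\gamma,\gamma'$ realize $\alpha=\alpha(p)$; their directions bound an arc of length $\alpha$ in the circle of directions at $p$. For small $t$, join $\gamma(t)$ to $\gamma'(t)$ by a curve that, rescaled by $1/t$, converges to this arc in the tangent cone. The closed sets $\{\rho_j=\rho\}$ cover the curve, and at least two of them meet it. By connectedness the curve contains a point $p'\in W$. If $t$ is small, a shortest path from $p$ to $p'$ lies in $D$ and forms an angle at most $\alpha/2$ with one of $\gamma,\gamma'$.

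Parametrize this path on $[0,l]$, from $p'$ to $p$, and let $F$ be the restriction of $\sin\rho$ to it. The first variation formula gives
\[
F'(l^-)\ge\cos\rho(p)\cos\frac{\alpha(p)}2\ge0,\qquad F'(0^+)\le\cos\rho(p')\cos\frac{\alpha(p')}2 .
\]
For the second inequality we used that the circle of directions at $p'$ has length at most $2\pi$, so that every direction is within $\pi-\alpha(p')/2$ of one of the two directions realizing $\alpha(p')$.

Since $F''\le-F<0$, we have $F'>0$ on $[0,l)$. Hence $\rho(p')<\rho(p)$, and $F^2+F'^2$ is nonincreasing. Therefore
\[
1-\omega(p')^2\ge F(0)^2+F'(0^+)^2\ge F(l)^2+F'(l^-)^2\ge1-\omega(p)^2,
\]
which contradicts the choice of $p$.
\end{proof}

\subsection{Main estimate}

For $2\le j\le n$ let $V_j$ be the cone over $\{\rho_j<\rho_k\text{ for all }k\ge2,\ k\ne j\}$. It contains $E_j$. Let $\cV$ consist of these sets, all the other chambers being empty.

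\begin{proposition}[Elimination Lemma]\label{prop:elim}
$\cV$ is a minimizer in $\X$, and $\mu_\cV=\nu$ in $E$.
\end{proposition}

\begin{proof}
\emph{Step 1: $\mu_\cV\le\nu$ in $E$.} It suffices to work near the cone over $W$, where $\rho\le\pi/3$ by Lemma \ref{lem:angle}. Let $u_j=\sfd(\cdot,E_j)$, which equals $r\sin\rho_j$ where $\rho_j<\pi/2$. Almost everywhere in $D$, $\langle\nabla\rho_j,\nabla\rho_k\rangle$ is the cosine of the angle between the shortest paths to $\overline D_j$ and $\overline D_k$.

Fix an open set $U$ compactly contained in $E\cap\{\rho<\pi/2\}$, and $\eta\in(0,1)$. By Lemma \ref{lem:angle}, compactness and the lower semicontinuity of angles, there is $\kappa>0$ such that, for $j\ne k$,
\begin{equation}\label{eq:gap}
|\nabla u_j-\nabla u_k|\ge1-\eta\qquad\text{a.e. on }U\cap\{\max(u_j,u_k)<u+\kappa\}.
\end{equation}
Indeed, the norm of the spherical part of $\nabla u_j-\nabla u_k$ has lower limit at least $2\omega$ as one approaches $\{u_j=u_k=u\}$. Since gradients agree almost everywhere on $\{u_j=u_k\}$, \eqref{eq:gap} shows that $W$ is negligible.

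For $\eps>0$ put
\[
u^\eps=-\eps\log\sum_je^{-u_j/\eps},\qquad a_j=\frac{e^{-u_j/\eps}}{\sum_ke^{-u_k/\eps}}.
\]
As $\eps\to0$ we have $a_j\to\chi_{V_j}$ and $\nabla u^\eps=\sum a_j\nabla u_j\to\nabla u$, boundedly and almost everywhere in $U$. The Laplacian comparison gives $\Delta u_j\le C_U$ in $U$. Since $\nabla a_j=-\eps^{-1}\sum_ka_ja_k(\nabla u_j-\nabla u_k)$, we obtain
\[
\frac12\sum_j|\nabla a_j|\le\frac1\eps\sum_{j<k}a_ja_k|\nabla u_j-\nabla u_k|,\qquad
\Delta u^\eps\le C_U-\frac1\eps\sum_{j<k}a_ja_k|\nabla u_j-\nabla u_k|^2 .
\]
Outside the set in \eqref{eq:gap} we have $a_ja_k\le e^{-\kappa/\eps}$. Letting $\eps\to0$ and then $\eta\to0$, we conclude that $\mu_\cV\le\nu+C_U\haus^3$ in $U$. As $\mu_\cV$ is singular and $\nu\ge0$, Step 1 follows.

\emph{Step 2: the boundary of $E$.} For a Lipschitz function $h$ with compact support in $\X$,
\[
\int_Eh\min\{u/\eps,1\}\de\nu=\int_E\min\{u/\eps,1\}\langle\nabla h,\nabla u\rangle+\frac1\eps\int_{\{0<u<\eps\}}h .
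\]
By \eqref{eq:mink}, the measures in the last term are locally bounded as $\eps\to0$. So $\nu$ is finite on bounded sets, and $\Delta u$ is a Radon measure on $\X$. The Gauss--Green formula for bounded divergence measure fields \cite[Section 5]{BPS2}, in which the interior normal trace is bounded by the supremum norm of the field, gives for $h\ge0$
\begin{equation}\label{eq:GG}
\int_Eh\de\nu\le\int_E\langle\nabla h,\nabla u\rangle+\int h\de P(E,\cdot).
\end{equation}
Near each point of $\partial E\setminus J$ the labeling $\cV$ is constant, and outside $\overline E$ it equals $\cE$. The closed set $J$ is $\haus^2$-null, so locally it can be covered by balls of arbitrarily small total perimeter, and it does not contribute. Hence $\cV$ is a partition of $\X$, and
\begin{equation}\label{eq:muV}
\mu_\cV=\mu_\cE-P(E,\cdot)+\mu_\cV|_E .
\end{equation}

\emph{Step 3: a logarithmic cut-off.} For $R>2$ let $\tau(r)=1$ on $[0,1]$ and $\tau(r)=(1-\log r/\log R)_+$ for $r\ge1$. Put $h=(\tau-u)_+$. For $\lambda\in(0,1)$ let $\cF_\lambda$ equal $\cV$ in $\{h>\lambda\}$ and $\cE$ elsewhere, and let
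\[
x(\lambda)=\mu_{\cF_\lambda}(B_{2R}(o))-\mu_\cE(B_{2R}(o))\ge0 .
\]
By \eqref{eq:glue}, \eqref{eq:muV} and the coarea formula,
\[
\int_0^1x(\lambda)\de\lambda=\int_Eh\de\mu_\cV-\int h\de P(E,\cdot)+\int_E|\nabla h| .
\]
On $E\cap\{h>0\}$ we have $|\nabla u|=1$, and so
\[
|\nabla h|=|\nabla u-\nabla\tau|\le1-\langle\nabla u,\nabla\tau\rangle+\tfrac12|\nabla\tau|^2=-\langle\nabla h,\nabla u\rangle+\tfrac12|\nabla\tau|^2 .
\]
By \eqref{eq:mink} and homogeneity, the set $\{0<u<1\}$ meets the sphere of radius $r\ge1$ in area at most $Cr$. Together with \eqref{eq:GG} this gives
\[
\int_0^1x(\lambda)\de\lambda+\int_Eh\de(\nu-\mu_\cV)\le\frac12\int_{\{0<u<1\}}|\nabla\tau|^2\le\frac C{\log R}.
\]
Both terms on the left are nonnegative, and $h>1/2$ on $B_{1/2}(o)$. Letting $R\to\infty$ we find that $\nu=\mu_\cV$ in $E\cap B_{1/2}(o)$.

Moreover $\cF_\lambda=\cV$ in $B_{1/2}(o)$ for $\lambda<1/2$. If a modification supported in this ball lowered the perimeter of $\cV$ by some $b>0$, applying it to $\cF_\lambda$ would give $x(\lambda)\ge b$ for almost every $\lambda<1/2$. This is impossible for large $R$. So $\cV$ is a minimizer in $B_{1/2}(o)$. Both conclusions extend to $\X$ by scaling.
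\end{proof}

We shall use Taylor's theorem \cite{Tay} in the following form: \emph{the conical minimizers in $\R^3$ are $\cC_0,\dots,\cC_3$}. It applies because the interface of a Euclidean minimizer is a minimal set in the sense of Almgren, see \cite{Alm} and \cite[Section 3]{CES}.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $n=2$. Then $\cV$ has one chamber, so $\nu=0$, and $\Delta f=-2f$ in $D$ by \eqref{eq:nu}. Suppose that $\max f<1$, and take $0<a<\max f$. Test the equation with $(f-a)_+/(1-f^2)$. Since $|\nabla f|^2=1-f^2$, we obtain $\haus^2(\{f>a\})=0$, which is absurd. So $D_1$ contains an open ball of radius $\pi/2$, and the same holds for $D_2$. The two centers are at distance $\pi$. By the maximal diameter theorem $S$ is a spherical suspension with these poles, and $D_1,D_2$ are its two halves.

Let $n\ge3$. We prove that $S$ is the round sphere, and Taylor's theorem then concludes the proof. By repeated use of Proposition \ref{prop:elim} we may assume that $n=3$. Eliminating any one chamber leaves a conical minimizer with two chambers. So $S$ is the suspension of a circle, and the other two of the sets $D_i$ lie on opposite sides of the equator. If $S$ is not round, the poles are its only singular points, and the equator is the same for the three eliminations. But $D_1,D_2,D_3$ cannot lie pairwise on opposite sides of it.
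\end{proof}

\section{Plateau's laws}\label{sec:5}

In this section $N\ge3$, and spaces are noncollapsed and without boundary unless otherwise stated.

\subsection{Persistence of flatness}

Let $e(x,r)$ be the infimum of the numbers $\eps$ for which there are a model $\cC=(C_i)$ and a map $\psi\colon B_r(x)\to\R^N$ with the following properties: $\psi(x)=0$; distances are distorted by at most $\eps r$; every point of $B_r(0)$ is within $\eps r$ of the image; and $\psi(E_i\cap B_r(x))$ lies within $\eps r$ of $C_i$ for each $i$.

By restriction, $e(y,s)\le C(r/s)e(x,r)$ if $\sfd(x,y)+s\le r$. Along a sequence as in Proposition \ref{prop:compact}, if $y_n\to y$ then
\begin{equation}\label{eq:semi}
e(y,r)\le C\liminf_ne(y_n,2r),\qquad\limsup_ne(y_n,r)\le Ce(y,2r).
\end{equation}
Local limits of models are models. Hence $x\in\Sigma$ is a Plateau point if and only if $\liminf_{r\to0}e(x,r)=0$.

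We need the Euclidean $\eps$-regularity theorem, due to Allard \cite{All} for $k=1$, to Simon \cite{Sim} for $k=2$, and to Colombo, Edelen and Spolaor \cite[Section 3]{CES} for $k=3$.
\begin{itemize}
\item[(R)] \emph{If minimizers in $\R^N$ converge to $\cC_k$, $1\le k\le3$, then eventually their interfaces are, in a fixed ball about the origin, small $C^1$ deformations of the interface of $\cC_k$.}
\end{itemize}

\begin{lemma}\label{lem:gap}
There is $\eps_*=\eps_*(N,q)>0$ such that every minimizer in $\R^N$ with $\limsup_{R\to\infty}e(0,R)\le\eps_*$ is a model.
\end{lemma}

\begin{proof}
Consider first a sequence of conical minimizers with $e(0,1)\to0$. It subconverges to some $\cC_k$. If $k=0$, its members eventually have one chamber, by \eqref{eq:density}. Otherwise (R) shows that their interfaces, being their own tangent cones at the origin, are eventually invariant along a subspace of dimension $N-3$. By Taylor's theorem they are models. This proves the lemma for conical minimizers.

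In general, after decreasing $\eps_*$, a blow-down of $\cE$ is some $\cC_k$ by \eqref{eq:semi}. If $k=0$ there is only one chamber. Otherwise, by (R) and Taylor's theorem, $\cE$ has a point with blow-up $\cC_k$. The density at that point equals the density at infinity, and Lemma \ref{lem:mono} concludes the proof.
\end{proof}

\begin{proposition}\label{prop:persist}
For every $\eps>0$ there is $\delta=\delta(\eps,N,q)>0$ with the following property. If $K\ge-\delta$, $\cE$ is a $\delta$-minimizer in $B_2(x)$ and $e(x,1)\le\delta$, then $e(y,r)\le\eps$ for all $y\in B_{1/2}(x)$ and $r\le1/2$.
\end{proposition}

\begin{proof}
We may assume that $C\eps\le\eps_*$, with $C$ as in \eqref{eq:semi}. Suppose that there are counterexamples with $\delta_n\to0$. We can choose $y_n,r_n$ such that $e(y_n,r_n)>\eps$, while $e(y_n,r)\le\eps$ for $2r_n\le r\le1/2$. Necessarily $r_n\to0$. By volume convergence and the Bishop--Gromov inequality, the spaces rescaled by $1/r_n$ at $y_n$ converge to $\R^N$. The partitions subconverge to a minimizer with $e(0,R)\le\eps_*$ for all $R\ge1$, which is a model by Lemma \ref{lem:gap}. Then \eqref{eq:semi} gives $e(y_n,r_n)\to0$, a contradiction.
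\end{proof}

\subsection{Construction of the charts}

Harmonic charts of $\X$ may distort angles without bound at small scales, so we cannot use them to reduce to the theorem of \cite{DDT}. We give a direct construction, which uses a different Euclidean norm at each place and scale.

\begin{proposition}\label{prop:chart}
For every $\alpha\in(0,1)$ there is $\delta=\delta(\alpha,N,q)>0$ such that, under the assumptions of Proposition \ref{prop:persist}, there is a $C^\alpha$ chart at $x$.
\end{proposition}

\begin{proof}
\emph{Step 1: local models.} Fix a small $\eta>0$ and put $r_0=10^{-3}$. We use the canonical Reifenberg theorem of \cite{CJN}, in its form for $\RCD$ spaces \cite{BNS,HP}. For small $\delta$, it identifies $B_{1/4}(x)$ homeomorphically with an open subset of $\R^N$ in such a way that, for all $y\in B_{1/8}(x)$ and $r\le r_0$, some Euclidean norm satisfies
\begin{equation}\label{eq:norm}
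\big||z-z'|_{y,r}-\sfd(z,z')\big|\le\eta r\qquad\text{on }B_{100r}(y).
\end{equation}
By connectedness, $B_{100r}(y)$ contains the ball of radius $99r$ about $y$ for this norm.

An almost isometry of a Euclidean ball is close to an isometry. So, for small $\delta$, Proposition \ref{prop:persist} provides a model for the norm $|\cdot|_{y,r}$ which is close to $\cE$. Write its chambers as $C_i=\{\ell_i>\ell_j\text{ for all }j\ne i\}$, with at most four affine functions $\ell_i$ whose gradients are the vertices of a regular simplex with unit edges. Put $m_i=\ell_i-\max_j\ell_j$, and $m_i=-\infty$ for the absent labels. Then
\begin{equation}\label{eq:model}
m_i\ge-\eta r\qquad\text{on }\overline E_i\cap B_{100r}(y).
\end{equation}

Put $r(t)=2^{-t}r_0$. For each integer $t\ge0$ take a maximal $r(t)/4$-separated subset of $B_{1/8}(x)$. Index all these points as $y_a$, with times $t_a$, radii $r_a=r(t_a)$ and functions $\ell_i^a,m_i^a$. Choose a smooth partition of unity $\lambda_a(z,t)$ on $B_{1/10}(x)\times[0,\infty)$ subordinate to the sets $B_{r_a}(y_a)\times(t_a-1,t_a+1)$. These sets have bounded overlap. Where two of them meet, the corresponding norms agree up to a factor $1+C\eta$. We measure spatial derivatives in these norms, and we may assume that $|\nabla^l\partial_t^m\lambda_a|\le Cr_a^{-l}$ for $l+m\le2$.

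Let $(z,t)$ lie in the sets with indices $a$ and $b$, let $r=r(t)$, and suppose that $m_i^a(z),m_j^a(z)\ge-2r$ with $i\ne j$. Within distance $5r$ of $z$ there is the center of a ball of radius $r$ that is bisected by $C_i^a$ and $C_j^a$. By \eqref{eq:model}, its two halves lie in $\overline E_i$ and $\overline E_j$, except for a layer of width $C\eta r$. So $\ell_i^b-\ell_j^b$ is at least $-C\eta r$ on one half and at most $C\eta r$ on the other. As it has unit gradient,
\begin{equation}\label{eq:consistent}
|(\ell_i^b-\ell_j^b)-(\ell_i^a-\ell_j^a)|\le C\eta r\qquad\text{on }B_{10r}(z).
\end{equation}
Choosing $j$ with $z\in\overline E_j$, we also see that $\max(m_i^a,-r)$ and $\max(m_i^b,-r)$ differ at $z$ by at most $C\eta r$, for every $i$.

\emph{Step 2: an isotopy through the scales.} Define
\[
w_i(z,t)=\sum_a\lambda_a(z,t)\max\{m_i^a(z),-r(t)\}.
\]
Then $\max_iw_i\ge-C\eta r$. If $w_i$ is maximal at $(z,t)$, then $z$ is within $C\eta r$ of $C_i^a$, and hence within $C\eta r$ of $\overline E_i$. Where $w_i,w_j>-r/2$ the truncation is inactive, and
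\[
w_i-w_j=\sum_a\lambda_a(\ell_i^a-\ell_j^a)
\]
is smooth. By \eqref{eq:consistent} it differs locally from the time independent affine function $\ell_i^a-\ell_j^a$ by a function $g$ with $|\nabla^l\partial_t^mg|\le C\eta r^{1-l}$ for $l+m\le2$.

We claim that there is a smooth vector field $\xi(z,t)$, with $|\xi|\le C\eta r$ and $|\nabla\xi|\le C\eta$, such that
\begin{equation}\label{eq:transport}
(\partial_t+\xi\cdot\nabla)(w_i-w_j)=0\qquad\text{wherever }w_i,w_j>-r/4 .
\end{equation}
Given $(z_0,t_0)$, let $I$ be the set of indices with $w_i>-3r/8$ there. In a neighborhood of size $cr$ in space and $c$ in time, we have $w_i>-r/2$ for $i\in I$ and $w_i<-r/4$ for $i\notin I$. For a fixed $i_0\in I$, the gradients of $w_i-w_{i_0}$, $i\in I\setminus\{i_0\}$, are uniformly independent. The least norm solution of the corresponding linear system satisfies the stated bounds. Since \eqref{eq:transport} is preserved by convex combinations, a second partition of unity proves the claim.

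Let $\Phi_t$ be the flow of $\xi$, starting from $U=\{|z-x|_{x,r_0}<r_0/4\}$. By \eqref{eq:norm}, points move by at most $C\eta r(t)$ in the distance $\sfd$ after time $t$. So the flow exists for all times and converges uniformly to a map $\Phi$. By \eqref{eq:transport}, the set of indices for which $w_i$ is maximal is constant along each trajectory. Hence
\begin{equation}\label{eq:into}
\Phi\big(\{w_i(\cdot,0)=\textstyle\max_jw_j(\cdot,0)\}\big)\subset\overline E_i .
\end{equation}

\emph{Step 3: conclusion.} For $z\ne z'$ in $U$ and integers $n\ge0$, let $d_n=|\Phi_n(z)-\Phi_n(z')|_{\Phi_n(z),r(n)}$. As long as $d_n\le r(n)/2$, the bound on $\nabla\xi$ and the comparability of the norms give $|d_{n+1}/d_n-1|\le C\eta$. At the first $n$ with $d_n>r(n)/2$, both $d_n$ and $\sfd(\Phi(z),\Phi(z'))$ are comparable to $2^{-n}$. Therefore
\[
c\,d_0^{1+C\eta}\le\sfd(\Phi(z),\Phi(z'))\le C\,d_0^{1-C\eta}.
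\]
By invariance of domain, $\Phi$ is a homeomorphism onto an open set. This set contains $x$ by a degree argument, since $\Phi$ moves points by at most $C\eta r_0$.

An open subset of $\overline E_i$ is contained in $E_i$. So, by \eqref{eq:into}, $\Phi$ maps the set where only $w_i(\cdot,0)$ is maximal into $E_i$, and the set where two or more are maximal into $\Sigma$. Finally, near $\Phi^{-1}(x)$ the differences between one maximal function and the others have independent gradients. In suitable smooth coordinates, the partition defined by the $w_i(\cdot,0)$ is therefore a model. For small $\eta$ we have obtained a $C^\alpha$ chart.
\end{proof}

\subsection{The singular set}

Call a set $A\subset\Sigma$ \emph{rough} if there is $\gamma>0$ such that $e(x,r)\ge\gamma$ for all $x\in A$ and $r\le\gamma$. The set $\cS$ is a countable union of rough sets. By \eqref{eq:semi}, Kuratowski limits of blow-ups of a rough set are rough. By Proposition \ref{prop:compact}, limits of junction points are junction points.

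\begin{proof}[Proof of Theorem \ref{thm:B}]
The statements are local, so by Theorem \ref{thm:A} we may assume that $\cE$ is a $\Lambda$-minimizer.

(i) At a Plateau point, Proposition \ref{prop:persist} applies after rescaling for every $\eps$. Hence $e(x,r)\to0$, and every blow-up is a centered model with $k+1$ chambers. The charts are given by Proposition \ref{prop:chart}.

(ii) Suppose that a rough set $A$ has $\haus^s(A)>0$, where either $s>N-3$, or $A\subset J$ and $s>N-4\ge0$. Consider all triples $(Y,\cF,A')$ in which $Y$ is an $\RCD(0,N)$ cone without boundary, $\cF$ is a minimizer in $Y$, and $A'$ is a rough set with $\haus^s(A')>0$. In the second case we require that $A'$ consist of junction points.

At $\haus^s$-almost every point of a set, its upper $\haus^s_\infty$-density is positive. Moreover $\haus^s_\infty$ is upper semicontinuous under Hausdorff convergence. So a suitable blow-up at almost any point of $A$ is such a triple, and the same is true at almost any point of $A'$ in a given triple.

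Choose a triple with $Y=\R^l\times C(Z)$ and $l$ as large as possible. Tangent cones at points outside $\R^l\times\{o\}$ split off $\R^{l+1}$. Hence, in every triple with this space $Y$, almost all of $A'$ lies in $\R^l\times\{o\}$. About each of these points $Y$ is a cone, so by Lemma \ref{lem:mono} we obtain triples in which $\cF$ is conical.

Among these choose one that is invariant along a subspace $H\subset\R^l$ of maximal dimension. If $\dim H<s$, then $\haus^s(H)=0$, and a blow-up at a suitable point of $A'\setminus H$ gains one more invariant direction. So $\dim H\ge s$.

In the first case $\cF$ is the product of $\R^{N-2}$ with a two-dimensional conical minimizer with at least two chambers, and Lemma \ref{lem:2d} applies. In the second case it is the product of $\R^{N-3}$ with a conical minimizer with at least three chambers in an $\RCD(0,3)$ cone $C(S)$. By \cite{Ket,LS}, $S$ is an Alexandrov surface of curvature at least $1$, and it has no boundary. So Theorem \ref{thm:C} applies. In both cases $\cF$ is a model in $\R^N$. But a model has no nonempty rough set, a contradiction.

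(iii) Let $N=3$, and recall that iterated blow-ups are blow-ups. At a junction point, a second blow-up is conical and has at least three chambers. By Theorem \ref{thm:C} the point is a Plateau point.

Let $x\in\cS$, and let $(Y,\cF)$ be a blow-up at $x$. It is centered and has two chambers. By Theorem \ref{thm:C}, $Y=\R\times C(\mathbb S^1_\beta)$, and the blow-ups and blow-downs of $\cF$ at the vertex have interface $\{0\}\times C(\mathbb S^1_\beta)$. Here $\beta<2\pi$, because $x\in\cS$. The two densities agree, so $\cF$ is itself this partition by Lemma \ref{lem:mono}.

Thus in every blow-up at every point of $\Sigma$, all the interface points other than the vertex are Plateau points. If distinct points $x_n$ of a rough set converged to $x\in\Omega$, rescaling by $\sfd(x_n,x)$ would give a blow-up with a rough point at distance $1$ from the vertex. So rough sets are locally finite, and $\cS$ is countable. By Proposition \ref{prop:chart}, the set of points without a $C^\alpha$ chart is locally rough.
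\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
(i) By Proposition \ref{prop:compact}, a blow-down of the minimizer is a centered minimizer with at least three chambers in an asymptotic cone of $\X$. Its blow-up at the vertex is conical, so by Theorem \ref{thm:C} the asymptotic cone is $\R^3$. By the equality case of the Bishop--Gromov inequality, $\X=\R^3$.

(ii) Proposition \ref{prop:compact} and Lemma \ref{lem:mono} do not use the absence of boundary. So a tangent cone $C(S)$ at a junction point carries a conical minimizer with at least three chambers. If $S$ is closed, Theorem \ref{thm:C} applies.

Otherwise, the double of $S$ is a closed Alexandrov surface of curvature at least $1$. The reflected partition has twice the perimeter of the original one, as one sees by reflecting Lipschitz approximations. It is a minimizer. Indeed, a competitor restricts to a competitor in each half, and perimeter measures in $C(S)$ do not charge the boundary, being concentrated on regular points \cite{BPS2}. By Theorem \ref{thm:C} the double is the round sphere, so $S$ is a hemisphere.

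The last assertion follows from Theorem \ref{thm:A}, because a convex body of $\R^3$ is an $\RCD(0,3)$ space whose perimeter is the relative one.
\end{proof}

\end{document}
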